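\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title[Regularity of toric varieties]{Lifted polytopes and the regularity \\
of toric varieties of fixed codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ideal of a projective toric variety of degree $e$ and
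codimension $c$ has Castelnuovo--Mumford regularity at most $(c+1)^2e$. The
variety need not be normal, and its dimension and the ground field are
arbitrary. Thus in each codimension the toric Eisenbud--Goto conjecture holds
up to a constant factor. The conjecture itself is not settled here. The proof
rests on a bound for the gap of an integer program by the volume of a lifted
polytope.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP^{n-1}$ be a nondegenerate projective variety of degree $e$
and codimension $c\ge1$, with homogeneous ideal $I$. Eisenbud and Goto
\cite{EG} conjectured that
\[
\reg I\le e-c+1 .
\]
This is true for curves \cite{GLP}. In general it fails so badly that no
polynomial in $e$ bounds the regularity (McCullough and Peeva \cite{MP}). It
remains open for {\it toric varieties}, by which we mean varieties
parametrized by monomials, normal or not.

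\vspace{1mm}

The purpose of this paper is to show that every toric variety satisfies
\[
\reg I\le (c+1)^2e
\]
(see Theorem~\ref{main}). The right hand side involves neither the dimension
of $X$ nor the number of variables. It follows that the largest regularity of
a toric variety of given codimension grows linearly with the degree, as the
conjecture predicts. We fall short of the conjecture in the coefficient of
$e$, which ought to be $1$.

\vspace{1mm}

Our main tool concerns integer programs. The exponents of the parametrization
form a configuration of lattice points, and a cost vector $w$ lifts it to a
polytope of one more dimension. We show that the optimal values of an integer
program with cost $w$ and of its linear relaxation differ by at most the
normalized volume of this polytope. Moreover, one can reach a solution this
good from any given solution by exchanging at most $e$ points at a time (see
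Theorem~\ref{gap}).

\vspace{1mm}

The closest earlier work is that of Peeva and Sturmfels \cite{PS}. They proved
the conjecture for toric varieties of codimension two. In arbitrary
codimension they gave the bound $nce/2$ \cite[(7.2)]{PS}, which comes from the
degree bound for Gr\"obner bases in \cite[Chapter 4]{St}. The factor $n$
matters even when $c$ is fixed and $X$ is not a cone, since $n$ can be of the
order of $e$, as for the hypersurface $x_1\cdots x_e=y_1\cdots y_e$. Caviglia
and Hilmer \cite{CH} recently obtained a bound free of $n$, namely
$e^e(e-1)$. Since $c+1\le e$, our bound is at most $e^3$. The conjecture is
also known for several classes of simplicial semigroup rings, for which we
refer to \cite{HH}, \cite{Ni} and \cite{GGG}.

Several ingredients of the proof are classical. Counting residue classes
modulo the lattice of one simplex goes back to Gomory \cite{Go}. We use all
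the simplices of a triangulation at once, through a half-open decomposition as
in \cite{KV}, and the resulting argument is a combinatorial relative of the
use of Fitting ideals in \cite{GLP}. Bounds for the gap in terms of
subdeterminants are due to Cook, Gerards, Schrijver and Tardos \cite{CGST},
and its relation with toric ideals was studied by Ho\c{s}ten and Sturmfels
\cite{HS}. We also use the secondary polytope of Gelfand, Kapranov and
Zelevinsky \cite{GKZ}.

\vspace{1mm}

Section 1 collects the facts that we need on toric ideals and triangulations.
Section 2 proves the estimate for the gap, and section 3 applies it to
syzygies.

\vspace{2mm}

{\bf Notations And Conventions}

\begin{enumerate}
\item We write $\NN$ for the set of nonnegative integers and put
$[n]=\{1,\ldots,n\}$. The standard basis of $\RR^n$ is
$\varepsilon_1,\ldots,\varepsilon_n$. Vectors are compared coordinatewise, and
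$|u|=\sum_ju_j$ for $u\in\NN^n$.

\item The field $k$ is arbitrary, and reduced homology has coefficients in
$k$. The complex with no faces has no homology, while the complex
$\{\emptyset\}$ has $\widetilde H_{-1}=k$.
\end{enumerate}

\section{Toric ideals and triangulations}

The material of this section is standard. We refer to \cite{St}, \cite{MS} and
\cite{DRS} for details.

\subsection{Toric varieties}

Let $M$ be a lattice of rank $d+1$ with a homomorphism $\deg:M\to\ZZ$, and let
$a_1,\ldots,a_n$ be distinct elements of degree one which generate $M$. Write
$Ax=\sum_jx_ja_j$ for $x\in\RR^n$, and put
\[
B=A(\NN^n),\qquad C=A(\RR_{\ge0}^n),\qquad P=\conv(a_1,\ldots,a_n).
\]
Let $T=k[y_1,\ldots,y_n]$ and $\mm=(y_1,\ldots,y_n)$. The {\it toric ideal}
$I\subset T$ is spanned by the binomials $y^u-y^{u'}$ with $Au=Au'$. It
defines a nondegenerate, geometrically integral variety $X\subset\PP^{n-1}$ of
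dimension $d$ and codimension $c=n-d-1$. We always assume that $c\ge1$.

If $\sigma\subset[n]$ indexes a basis of $M_\RR$, we write $C_\sigma$ for the
cone spanned by this basis and $m_\sigma$ for the index in $M$ of the lattice
that it generates. The measure $\Vol$ on the hyperplane $\deg=1$ is normalized
so that the simplex with vertices $a_i$, $i\in\sigma$, has volume $m_\sigma$.
Then the degree of $X$ is $e=\Vol(P)$ \cite[Theorem 4.16]{St}. We put
\[
e_j=\Vol\big(\conv(a_i\mid i\ne j)\big)\le e .
\]

For $b\in C$ let
\[
\Omega_b=\{x\in\RR^n_{\ge0}\mid Ax=b\}.
\]
This is a polytope of dimension at most $c$, and the coordinates of each of
its points add up to $\deg b$. It contains an integer point if and only if
$b\in B$.

We shall use the following theorem of Minkowski and Radon twice (see
\cite[\S34]{BF}).

\begin{Lemma}
\label{centroid}
Let $K$ be a nonempty polytope of dimension at most $c$, and let $x$ be its
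centroid. If $f$ is an affine function which is nonnegative on $K$, then
$\max_Kf\le(c+1)f(x)$.
\end{Lemma}

\subsection{Regular triangulations}

For $w\in\RR^n$ and $b\in C$, put
\[
\psi_w(b)=\min\{w\cdot x\mid x\in\Omega_b\}.
\]
We call $w$ {\it generic} if no linear form on $M_\RR$ takes the value $w_j$
at $a_j$ for all the members $a_j$ of a linearly dependent subset. This
excludes finitely many hyperplanes in $\RR^n$. A generic $w$ determines a
triangulation of $P$. We denote by $\TT_w$ the set of its maximal simplices,
regarded as subsets of $[n]$. For each $\sigma\in\TT_w$ there is a linear form
$\lambda_\sigma$ on $M_\RR$ with the following properties.
\begin{enumerate}
\item The number $r_\sigma(j)=w_j-\lambda_\sigma(a_j)$ is zero for
$j\in\sigma$ and positive for $j\notin\sigma$.
\item For $b\in C$ we have $\lambda_\sigma(b)\le\psi_w(b)$, with equality if
and only if $b\in C_\sigma$.
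\end{enumerate}
The cones $C_\sigma$ cover $C$ and have disjoint interiors, so that
$\sum_{\sigma\in\TT_w}m_\sigma=e$.

\subsection{Divisor complexes}

For $F\subset[n]$ put $a_F=\sum_{j\in F}a_j$. Given $b\in M$ and
$H\subset[n]$, consider the simplicial complex
\[
\Delta_b(H)=\{F\subset H\mid b-a_F\in B\}.
\]
It has no faces unless $b\in B$. The Koszul complex gives an isomorphism
$\Tor_i^T(T/I,k)_b\cong\widetilde H_{i-1}(\Delta_b([n]))$
\cite[Theorem 9.2]{MS}. Hence
\begin{equation}
\label{regformula}
\reg I-1=\max\{\deg b-i\mid \widetilde H_{i-1}(\Delta_b([n]))\ne0\}.
\end{equation}
If $j\in H$, the deletion of $j$ from $\Delta_b(H)$ is
$\Delta_b(H\setminus j)$, and its link is $\Delta_{b-a_j}(H\setminus j)$. We
therefore have an exact sequence
\begin{equation}
\label{linkdel}
\widetilde H_{i-1}(\Delta_b(H\setminus j))\longrightarrow
\widetilde H_{i-1}(\Delta_b(H))\longrightarrow
\widetilde H_{i-2}(\Delta_{b-a_j}(H\setminus j)).
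\end{equation}

\section{Exchanges and lifted polytopes}

\subsection{A criterion for the existence of an exchange}

\begin{Definition}
Let $u\in\NN^n$. A {\it short exchange} replaces $u$ by $u-v+v'$, where
$v,v'\in\NN^n$ satisfy $v\le u$, $Av=Av'$ and $|v|\le e$.
\end{Definition}

In this subsection we fix a generic $w$ and write $\psi=\psi_w$. Choose a
point $q$ in the interior of $C$ which lies on no hyperplane spanned by some
of the $a_j$. For $p\in C$ there is a unique simplex $\sigma(p)\in\TT_w$ such
that $p+tq$ is in the interior of $C_{\sigma(p)}$ for all small $t>0$.

Let $\sigma\in\TT_w$, and write $p_i$ and $q_i$ for the coordinates of $p$ and
$q$ in the basis $(a_i)_{i\in\sigma}$. No $q_i$ is zero. We have
$\sigma(p)=\sigma$ if and only if $p_i\ge0$ whenever $q_i>0$, and $p_i>0$
whenever $q_i<0$. Define
\[
Z_\sigma=\{z\in M\mid 0\le z_i<1\text{ if }q_i>0,\quad
0<z_i\le1\text{ if }q_i<0\}.
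\]
This is a set of representatives for $M$ modulo the lattice generated by
$(a_i)_{i\in\sigma}$, so it has $m_\sigma$ elements. Each $z\in Z_\sigma$ lies
in $C$ and satisfies $\sigma(z)=\sigma$. Thus the sets $Z_\sigma$ are disjoint
and their union $Z$ has exactly $e$ elements.

Every $p\in C\cap M$ can be written as $p=z+As$, where $z\in Z_{\sigma(p)}$
and $s\in\NN^n$ is supported on $\sigma(p)$. Since $\psi$ agrees with
$\lambda_{\sigma(p)}$ on $C_{\sigma(p)}$, we then have
\begin{equation}
\label{linear}
\lambda_{\sigma(p)}(p)=\psi(z)+w\cdot s .
\end{equation}

\begin{Proposition}
\label{cycle}
Let $u\in\NN^n$. Suppose that there is a map $\iota:Z\to[n]$ such that
\begin{enumerate}
\item $\iota(z)\notin\sigma(z)$ for every $z\in Z$, and
\item $\iota^{-1}(j)$ has at most $u_j$ elements for every $j$.
\end{enumerate}
Then some short exchange strictly decreases $w\cdot u$.
\end{Proposition}

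\begin{proof}
For each $z\in Z$, decompose the point $z+a_{\iota(z)}$ as above:
\begin{equation}
\label{step}
z+a_{\iota(z)}=z^*+As(z).
\end{equation}
Put $j=\iota(z)$, $\sigma=\sigma(z)$ and $\tau=\sigma(z^*)=\sigma(z+a_j)$. By
(\ref{linear}),
\begin{equation}
\label{cost}
\psi(z^*)+w\cdot s(z)=\lambda_\tau(z)+\lambda_\tau(a_j)\le\psi(z)+w_j .
\end{equation}

We claim that equality in (\ref{cost}) forces
$\lambda_\tau(q)<\lambda_\sigma(q)$. Indeed, equality means that
$\lambda_\tau(z)=\psi(z)=\lambda_\sigma(z)$ and that $j\in\tau$. As
$j\notin\sigma$, we have $\tau\ne\sigma$. For small $t>0$ the point $z+tq$ is
in the interior of $C_\sigma$, and hence outside $C_\tau$. Therefore
$\lambda_\tau(z+tq)<\lambda_\sigma(z+tq)$, which gives the claim.

The map $z\mapsto z^*$ sends the finite set $Z$ to itself, so it has a
periodic orbit $Y\subset Z$. The function $z\mapsto\lambda_{\sigma(z)}(q)$
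cannot strictly decrease at every step of this orbit. By the claim,
(\ref{cost}) is strict for at least one $z\in Y$. Put
\[
v=\sum_{z\in Y}\varepsilon_{\iota(z)},\qquad v'=\sum_{z\in Y}s(z).
\]
Summing (\ref{step}) and (\ref{cost}) over $Y$, we obtain $Av=Av'$ and
$w\cdot v'<w\cdot v$. Finally $v\le u$ by condition (2), and
$|v|=\#Y\le e$.
\end{proof}

\subsection{The gap of an integer program}

\begin{Definition}
Let $w\in\RR^n$ be arbitrary. The {\it lifted polytope} is
\[
P_w=\conv\big((a_1,w_1),\ldots,(a_n,w_n)\big)\subset\{\deg=1\}\times\RR .
\]
We denote by $V(w)$ its volume for the product of $\Vol$ and Lebesgue measure,
multiplied by $d+1$.
\end{Definition}

The function $V$ is continuous. The polytope $P_{-\varepsilon_j}$ is a pyramid
of height one over $\conv(a_i\mid i\ne j)$, so that
\begin{equation}
\label{pyramid}
V(-\varepsilon_j)=e_j .
\end{equation}

\begin{Lemma}
\label{load}
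If $w$ is generic, then $V(w)>0$, and for every $j\in[n]$ we have
\[
\sum_{\sigma\in\TT_w}m_\sigma r_\sigma(j)\le V(w).
\]
\end{Lemma}

\begin{proof}
Since $c\ge1$ and $w$ is generic, $P_w$ has dimension $d+1$. The simplices
$\sigma\in\TT_w$ lift to the lower facets of $P_w$. The point $(a_j,w_j)$ is
at height $r_\sigma(j)$ above the hyperplane of the facet indexed by $\sigma$.
Hence the pyramid over this facet with apex $(a_j,w_j)$ has normalized volume
$m_\sigma r_\sigma(j)$. Pyramids over distinct facets of $P_w$ with a common
apex in $P_w$ lie in $P_w$ and have disjoint interiors. The inequality
follows.
\end{proof}

\begin{Theorem}
\label{gap}
Let $w\in\RR^n$ and $u\in\NN^n$, and put $b=Au$. There is a vector
$u'\in\NN^n$, obtained from $u$ by finitely many short exchanges, such that
\[
w\cdot u'\le\psi_w(b)+V(w).
\]
\end{Theorem}

\begin{proof}
Assume first that $w$ is generic. There are finitely many integer points in
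$\Omega_b$. It is therefore enough to show that a short exchange strictly
decreases $w\cdot u$ whenever $w\cdot u>\psi_w(b)+V(w)$. Under this assumption
we have, for every $\sigma\in\TT_w$,
\[
g_\sigma:=\sum_ju_jr_\sigma(j)=w\cdot u-\lambda_\sigma(b)
\ge w\cdot u-\psi_w(b)>V(w).
\]
For $z\in Z_\sigma$ and $j\in[n]$ put
\[
f(z,j)=\frac{u_jr_\sigma(j)}{g_\sigma}.
\]
These numbers are nonnegative, they vanish when $j\in\sigma(z)$, and
$\sum_jf(z,j)=1$ for every $z$. By Lemma~\ref{load},
\[
\sum_{z\in Z}f(z,j)\le\frac{u_j}{V(w)}\sum_{\sigma\in\TT_w}m_\sigma r_\sigma(j)
\le u_j .
\]
Let $Y\subset Z$, and let $J$ be the set of indices $j$ such that
$j\notin\sigma(z)$ for some $z\in Y$. Then
\[
\#Y=\sum_{z\in Y}\sum_{j\in J}f(z,j)\le\sum_{j\in J}u_j .
\]
Hall's marriage theorem, applied with $u_j$ copies of each index $j$, now
gives a map $\iota$ as in Proposition~\ref{cycle}. This settles the generic
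case.

For arbitrary $w$, choose generic vectors $w^{(\nu)}$ converging to $w$ and
apply the generic case to each of them. After passing to a subsequence, the
resulting vector $u'$ is independent of $\nu$. Both $\psi_w(b)$ and $V(w)$ are
continuous in $w$, so the inequality passes to the limit.
\end{proof}

\begin{Corollary}
\label{coordinate}
Let $u\in\NN^n$ and $j\in[n]$. Suppose that some point $x\in\Omega_{Au}$ has
$x_j>e_j$. Then finitely many short exchanges lead from $u$ to a vector $u'$
with $u'_j\ge1$. In particular $Au-a_j\in B$.
\end{Corollary}

\begin{proof}
Take $w=-\varepsilon_j$ in Theorem~\ref{gap}. By (\ref{pyramid}) we obtain
$u'_j\ge x_j-e_j>0$.
\end{proof}

\begin{Remark}
The coefficient of $V(w)$ in Theorem~\ref{gap} cannot be lowered. For $e\ge2$
take $a_1=(1,0)$, $a_2=(1,1)$, $a_3=(1,e)$ and $w=\varepsilon_2$, so that
$V(w)=e$. If $b=(e-1)a_2$, then $\psi_w(b)=0$, while the only integer point of
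$\Omega_b$ has cost $e-1$.
\end{Remark}

\section{Regularity}

\subsection{The main theorem}

\begin{Theorem}
\label{main}
Let $I$ be the ideal of a projective toric variety of degree $e$ and
codimension $c\ge1$ over a field. Then
\[
\reg I\le(c+1)^2e .
\]
\end{Theorem}

We shall bound the regularity in terms of $\sum_je_j$. This sum has $n$ terms,
but the next lemma shows that $c$ and $e$ already control it.

\begin{Lemma}
\label{sum}
We have $\sum_{j=1}^ne_j\le c(c+1)e$.
\end{Lemma}

\begin{proof}
For a triangulation $\TT$ of $P$ with vertices among the $a_j$, define a
vector $\ell(\TT)\in\RR^n_{\ge0}$ by
\[
\ell_j(\TT)=\sum_{\sigma\in\TT,\ j\notin\sigma}m_\sigma ,
\]
where $\sigma$ runs over maximal simplices. Let $K$ be the convex hull of
these vectors; it is a reflected translate of the secondary polytope
\cite[Chapter 7]{GKZ}. Each maximal simplex omits exactly $c$ indices. Hence
the coordinates of every point of $K$ add up to $ce$. Moreover
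\[
A\,\ell(\TT)=e\sum_ja_j-\sum_{\sigma\in\TT}m_\sigma a_\sigma
=e\sum_ja_j-(d+1)\int_Pp\,d\Vol(p)
\]
is independent of $\TT$. Thus $K$ lies in a translate of $\ker A$, and
$\dim K\le c$.

If $e_j>0$, triangulate $\conv(a_i\mid i\ne j)$ and add the pyramids with apex
$a_j$ over the boundary simplices visible from $a_j$, if there are any. This
gives a triangulation $\TT$ of $P$ with $\ell_j(\TT)=e_j$. So for every $j$
the maximum of the $j$-th coordinate on $K$ is at least $e_j$. If $\bar\ell$
is the centroid of $K$, Lemma~\ref{centroid} gives
$e_j\le(c+1)\bar\ell_j$. Now sum over $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Suppose that some $a_j$ is not in the linear span of the others. Then it
occurs in no relation, and $M$ is the direct sum of $\ZZ a_j$ and the lattice
generated by the other points. Omitting $a_j$ changes none of $c$, $e$ and
$\reg I$. We may therefore assume that there is no such point.

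For each $j$, the points other than $a_j$ then define a nondegenerate toric
variety of codimension $c-1$, whose degree is at least $c$. The number $e_j$
is this degree multiplied by the index of their lattice in $M$. Hence
\begin{equation}
\label{lower}
e_j\ge c\qquad(j\in[n]).
\end{equation}

\vspace{1mm}

{\it Removing the small coordinates.}
For $b\in C$ let $\mu_j(b)$ be the maximum of the $j$-th coordinate on
$\Omega_b$. Consider the triples $(b,H,i)$ with $b\in B$, $H\subset[n]$ and
$i\in\NN$ which satisfy the following conditions.
\begin{enumerate}
\item[(a)] $\widetilde H_{i-1}(\Delta_b(H))\ne0$.
\item[(b)] $\deg b-i=\reg I-1$.
\item[(c)] $\mu_j(b)<c+1$ for every $j\notin H$.
\end{enumerate}
By (\ref{regformula}) there is such a triple with $H=[n]$. Choose one for
which $H$ has as few elements as possible. We claim that
\begin{equation}
\label{large}
\mu_j(b)\ge c+1\qquad(j\in H).
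\end{equation}

Suppose on the contrary that $\mu_j(b)<c+1$ for some $j\in H$. By
(\ref{linkdel}), one of the triples
\[
(b,\,H\setminus j,\,i),\qquad(b-a_j,\,H\setminus j,\,i-1)
\]
satisfies (a). Nonvanishing of the homology forces its first entry to lie in
$B$ and its last entry to be nonnegative. Condition (b) holds for both
triples, and (c) is clear for the first. For the second we have
$\Omega_{b-a_j}+\varepsilon_j\subset\Omega_b$, so that
$\mu_l(b-a_j)\le\mu_l(b)$ for all $l$, and (c) holds as well. This contradicts
the choice of $H$ and proves (\ref{large}).

\vspace{1mm}

{\it Bounding the remaining coordinates.}
Let $x$ be the centroid of $\Omega_b$. By (\ref{large}) and
Lemma~\ref{centroid}, we have $x_l\ge1$ for every $l\in H$. We claim that
$x_j\le e_j$ for every $j\in H$.

Suppose that $j\in H$ and $x_j>e_j$. Let $F$ be a face of $\Delta_b(H)$ which
does not contain $j$. Then $b-a_F\in B$, and the point
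$x-\sum_{l\in F}\varepsilon_l$ lies in $\Omega_{b-a_F}$ and has $j$-th
coordinate $x_j$. Corollary~\ref{coordinate} gives $b-a_F-a_j\in B$, which
means that $F\cup\{j\}$ is a face. Thus $\Delta_b(H)$ is a cone with apex $j$,
contrary to (a).

\vspace{1mm}

{\it Conclusion.}
For $j\in H$ we have just seen that $x_j\le e_j$. For $j\notin H$, condition
(c) gives $x_j<c+1$. In view of (\ref{lower}), the strict inequality
$x_j<\frac{c+1}{c}e_j$ holds in both cases. By Lemma~\ref{sum},
\[
\reg I-1\le\deg b=\sum_jx_j<\frac{c+1}{c}\sum_je_j\le(c+1)^2e .
\]
Since both ends are integers, the theorem follows. \qed

\subsection{The order of growth}

\begin{Corollary}
For $c\ge1$ and $e\ge c+1$, let $\rho(c,e)$ be the largest regularity of the
ideal of a projective toric variety of codimension $c$ and degree $e$, the
dimension being arbitrary. Then
\[
e-c+1\le\rho(c,e)\le(c+1)^2e .
\]
\end{Corollary}

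\begin{proof}
The upper bound is Theorem~\ref{main}. The lower bound is attained by a
familiar monomial curve. Put $m=e-c+1\ge2$, and take the $c+2$ points $(1,t)$
with $t\in\{0,1\}\cup\{m,m+1,\ldots,e\}$. They define a curve of degree $e$
and codimension $c$. Index the variables by $t$. The only monomials of
multidegree $(m,m)$ are $y_1^m$ and $y_0^{m-1}y_m$. They are coprime, so their
difference lies in $I$ but not in $\mm I$. Hence $\reg I\ge m$.
\end{proof}

\begin{Remark}
The toric Eisenbud--Goto conjecture says that $\rho(c,e)=e-c+1$. For $c\ge2$
it cannot be reached by improving Lemma~\ref{sum} alone. Indeed
$e_j\ge\ell_j(\TT)$ for every triangulation $\TT$, and therefore
$\sum_je_j\ge ce$.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{BF} T. Bonnesen and W. Fenchel, {\it Theorie der konvexen K\"orper},
Springer, 1934.

\bibitem{CH} G. Caviglia and K. Hilmer, {\it Bounds for regularity of toric
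varieties in terms of multiplicity}, arXiv:2610.03368.

\bibitem{CGST} W. Cook, A. M. H. Gerards, A. Schrijver and \'E. Tardos,
{\it Sensitivity theorems in integer linear programming}, Math. Programming 34
(1986), 251--264.

\bibitem{DRS} J. A. De Loera, J. Rambau and F. Santos, {\it Triangulations},
Springer, 2010.

\bibitem{EG} D. Eisenbud and S. Goto, {\it Linear free resolutions and minimal
multiplicity}, J. Algebra 88 (1984), 89--133.

\bibitem{GGG} I. Garc\'ia-Marco, P. Gimenez and M. Gonz\'alez-S\'anchez,
{\it Castelnuovo--Mumford regularity of toric varieties with at most one
singular point}, arXiv:2603.18162.

\bibitem{GKZ} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky,
{\it Discriminants, Resultants, and Multidimensional Determinants},
Birkh\"auser, 1994.

\bibitem{Go} R. E. Gomory, {\it On the relation between integer and noninteger
solutions to linear programs}, Proc. Nat. Acad. Sci. U.S.A. 53 (1965),
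260--265.

\bibitem{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, {\it On a theorem of
Castelnuovo, and the equations defining space curves}, Invent. Math. 72
(1983), 491--506.

\bibitem{HH} J. Herzog and T. Hibi, {\it Castelnuovo--Mumford regularity of
simplicial semigroup rings with isolated singularity}, Proc. Amer. Math. Soc.
131 (2003), 2641--2647.

\bibitem{HS} S. Ho\c{s}ten and B. Sturmfels, {\it Computing the integer
programming gap}, Combinatorica 27 (2007), 367--382.

\bibitem{KV} M. K\"oppe and S. Verdoolaege, {\it Computing parametric rational
generating functions with a primal Barvinok algorithm}, Electron. J. Combin.
15 (2008), R16.

\bibitem{MP} J. McCullough and I. Peeva, {\it Counterexamples to the
Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. 31 (2018),
473--496.

\bibitem{MS} E. Miller and B. Sturmfels, {\it Combinatorial Commutative
Algebra}, Springer, 2005.

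\bibitem{Ni} M. J. Nitsche, {\it Castelnuovo--Mumford regularity of seminormal
simplicial affine semigroup rings}, J. Algebra 368 (2012), 345--357.

\bibitem{PS} I. Peeva and B. Sturmfels, {\it Syzygies of codimension 2 lattice
ideals}, Math. Z. 229 (1998), 163--194.

\bibitem{St} B. Sturmfels, {\it Gr\"obner Bases and Convex Polytopes},
University Lecture Series 8, Amer. Math. Soc., 1996.

\end{thebibliography}

\end{document}
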